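\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}

\title[Large deviations in a Gaussian potential]{Large deviations for a classical particle in a Gaussian random potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\mb}[1]{{\mathbf #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\begin{abstract}
The solution $X_t$ of Newton's equation in a stationary Gaussian potential of finite range on $\bb R^d$, $d\ge2$, is studied at fixed energy. Under a polynomial lower bound on the spectral density, $X_t/t$ is shown to satisfy an annealed large deviations principle, with a finite convex rate that vanishes only at the origin. The energy and the strength of the potential are arbitrary.
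\end{abstract}

\maketitle

\section{Main results}
\subsection{Outline of the results}
Let $V$ be a stationary random field on $\bb R^d$, and let a particle move according to
\begin{equation}\label{e:newton}
\dot X_t=P_t,\qquad \dot P_t=-\nabla V(X_t).
\end{equation}
If $V$ is multiplied by a vanishing constant and time is suitably rescaled, the momentum converges to a diffusion on a sphere \cite{KP}, and the position behaves like a centred random walk. For such a walk, Cram\'er's theorem says that a mean velocity close to $v$ is kept up to time $t$ with probability about $\exp(-tI(v))$, where $I$ is convex and is positive for $v\ne0$.

We prove the same statement for \eqref{e:newton} without any scaling of the potential, for a class of Gaussian fields. In this regime the particle may come back many times to places it has already seen, and no ergodicity or hyperbolicity of the flow is available. The proofs rely instead on Liouville's theorem, on time reversal, and on local changes of the potential.

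\subsection{Mathematical setting}
Throughout, $d\ge2$ and $Q=[0,1[^d$. The closed ball of centre $x$ and radius $r$ is $B_r(x)$, and $B_r=B_r(0)$. Lebesgue measure is denoted by $|\cdot|$, and $\|f\|_{C^j(A)}$ is the supremum of $|\partial^\beta f(x)|$ over $x\in A$ and $|\beta|\le j$.

Let $W$ be a white noise on $\bb R^d$, with law $\bb P$ and expectation $\bb E$, and set
\begin{equation*}
V(x)=\int k(x-y)\,W(dy).
\end{equation*}
The real kernel $k$ is subject to two standing assumptions.
\begin{enumerate}[{(A}1{)}]
\item $k\in C^4(\bb R^d)$, and $k$ vanishes outside $B_1$.
\item $|\hat k(\xi)|\ge c\,(1+|\xi|)^{-m}$ for some $c>0$, $m\in\bb N$ and all $\xi\in\bb R^d$.
\end{enumerate}
By (A1), $V$ is a.s.\ of class $C^3$ and grows at most linearly, so \eqref{e:newton} defines a global flow $(\Phi_t)_{t\in\bb R}$.

Fix an energy $E\in\bb R$. A \emph{state} is a pair $\zeta=(x,p)$ with $|p|^2/2+V(x)=E$. The flow preserves the Liouville measure on states
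\begin{equation*}
\mu_V(d\zeta)=\big(2E-2V(x)\big)^{(d-2)/2}\,\mb 1_{\{V(x)<E\}}\,dx\,d\omega,\qquad \omega=p/|p|\in S^{d-1}.
\end{equation*}
The noise and the initial state are sampled from the microcanonical law
\begin{equation*}
\mb P(dW,d\zeta)=Z^{-1}\,\bb P(dW)\,\mb 1_Q(x)\,\mu_V(d\zeta),
\end{equation*}
where $Z\in\,]0,+\infty[$ is the normalisation. Its expectation is $\mb E$. Since $\mu_V$ is invariant under the flow and $\bb P$ under translations, $(X_t)_{t\in\bb R}$ has stationary increments under $\mb P$. By the Cauchy--Schwarz inequality, $\mb P(A)\le C\,\bb P(A)^{1/2}$ for events $A$ that depend on $W$ only.

\subsection{Some examples}
\begin{enumerate}[\upshape(a)]
\item Let $f(x)=\prod_ie^{-x_i}\mb 1_{[0,\delta]}(x_i)$. Then $|\hat f(\xi)|\ge c(1+|\xi|)^{-d}$, and for small $\delta$ the sixfold convolution $k=f^{*6}$ satisfies (A1) and (A2).
\item Wendland's radial functions of class $C^4$ \cite[Chapters 9--10]{W} have positive Fourier transform and satisfy (A1) and (A2). They give isotropic potentials. If $k_1$ is one of them, and $k_0$ satisfies (A1) with $\hat k_0\ge0$, then $k_0+\eps k_1$ is allowed for every $\eps>0$.
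\item If $k$ is allowed, so is $\beta k$ for every coupling constant $\beta\neq0$.
\end{enumerate}

\subsection{Large deviations results}
\begin{definition}
Let $I\colon\bb R^d\to[0,+\infty]$ have compact sublevel sets. Random vectors $(Y_t)_{t>0}$ satisfy a \emph{large deviations principle} with rate $I$ if
\begin{equation*}
\varlimsup_{t\to+\infty}\frac1t\log\mb P(Y_t\in\mc C)\le-\inf_{\mc C}I,\qquad
\varliminf_{t\to+\infty}\frac1t\log\mb P(Y_t\in\mc O)\ge-\inf_{\mc O}I
\end{equation*}
for all closed $\mc C$ and open $\mc O$.
\end{definition}

For $v\in\bb R^d$ and $r>0$, let $[0,tv]$ be the segment from $0$ to $tv$, and define
\begin{gather}
\mc T_t(v,r):=\big\{|X_t-tv|<rt,\ \dist(X_s,[0,tv])<rt\text{ for all }s\in[0,t]\big\},\nonumber\\
\label{e:I}
I(v):=\sup_{r>0}\,\varlimsup_{t\to+\infty}-\frac1t\log\mb P(\mc T_t(v,r)).
\end{gather}

\begin{proposition}\label{p:I}
$I$ is finite and convex, and there are $c,C>0$ such that
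\begin{equation*}
c|v|^5-C\le I(v)\le C(|v|+|v|^5),\qquad v\in\bb R^d.
\end{equation*}
\end{proposition}

\begin{theorem}\label{t:ld}
$(X_t/t)_{t>0}$ satisfies a large deviations principle with rate $I$.
\end{theorem}

\begin{theorem}\label{t:pos}
For each $a>0$ there are $c_a,C_a>0$ such that
\begin{equation*}
\mb P\Big(\sup_{0\le s\le t}|X_s|\ge at\Big)\le C_a\,e^{-c_at},\qquad t>0.
\end{equation*}
In particular $I(v)=0$ if and only if $v=0$.
\end{theorem}

\begin{remark}
By Markov's inequality and the Borel--Cantelli lemma, Theorem~\ref{t:pos} has a quenched version. For a.e.\ $V$ and all $a>0$, the $\mu_V$-measure of the states over $Q$ with $\sup_{s\le t}|X_s|\ge at$ decays exponentially in $t$. Since $E$ is arbitrary, it follows that for a.e.\ $V$ one has $X_t/t\to0$ for Lebesgue-a.e.\ initial condition in $\bb R^{2d}$.
\end{remark}

\subsection{Outlook}
Most of what is known about \eqref{e:newton} concerns weak coupling. See \cite{KP} for $d\ge3$, \cite{DGL} for $d=2$, and \cite{KR} for spatial diffusion on longer time scales. At fixed coupling, the closest work is that of Knauf and Schumacher \cite{KS}, on lattice and Poisson potentials. They prove that the asymptotic velocity exists, and raise the question whether it vanishes at large energy for $d\ge2$. Their Example~3.7 shows that randomness alone does not suffice. Theorem~\ref{t:pos} settles the corresponding question for the present class, at all energies and with an exponential bound. Such a bound does not follow from the vanishing of the velocity. In a periodic Lorentz gas with infinite horizon the velocity is zero, yet a free flight of length $t$ has polynomially small probability.

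Large deviations principles are known for random walks in random environments \cite{V}, and for some deterministic walks and processes with jumps in random environments \cite{M}. We know of none in the literature for \eqref{e:newton} in dimension $d\ge2$.

Several of our tools are borrowed. Concatenation of bridges goes back to Hammersley and Welsh \cite{HW}, and Theorem~\ref{t:pos} is an analogue of the theorem of Duminil-Copin and Hammond \cite{DH} on self-avoiding walks, with a different proof. The estimates on the range are of lattice animal type \cite{CGGK}. Connecting trajectories by adding a potential is a standard device in Hamiltonian dynamics, see for instance \cite{FR}. Lemma~\ref{l:flux} plays a local modification against stationarity, in the manner of \cite{BK}. Modifying a Gaussian medium just ahead of a deterministic path appears in the work of LaGatta and Wehr \cite{LW} on random geodesics.

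We do not determine the order of $I(v)$ as $v\to0$, and we do not prove a quenched large deviations principle. The method does not cover Poisson potentials or hard scatterers, where local modifications are much more constrained.

\section{The potential and its perturbations}
This section contains the estimates on $V$ along a trajectory, and the deterministic lemmas used to steer the particle. We fix a unit vector $u$, call $x\cdot u$ the \emph{height} of $x$, and write $x^\perp=x-(x\cdot u)u$. Constants $c,C>0$ may change from line to line. They depend on $d,k,E,u$ and on the parameters shown as subscripts. States and trajectories for other potentials always have the same energy $E$.

Let $\Sigma_h$ be the set of states with $x\cdot u=h$ and $p\cdot u>0$. Through $(x^\perp,p^\perp)$ we regard it as an open subset of $\bb R^{2d-2}$. In these coordinates the flux of $\mu_V$ is Lebesgue measure. Thus passage maps between such sections preserve volume, and for $G\subset\Sigma_h$ and an interval $J$
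\begin{equation}\label{e:flux}
\mu_V\{\Phi_s\zeta:\ s\in J,\ \zeta\in G\}\le|J|\,|G|,
\end{equation}
with equality if $(s,\zeta)\mapsto\Phi_s\zeta$ is injective. We will use the windows
\begin{equation*}
\Sigma(y,M):=\{(x,p)\in\Sigma_{y\cdot u}:\ |x-y|\le1,\ p\cdot u\ge1/M,\ |p|\le M\}.
\end{equation*}

For $g\in L^2(\bb R^d)$, $q>1$ and measurable $F$ with values in $[0,1]$, the Cameron--Martin formula and H\"older's inequality give
\begin{equation}\label{e:CM}
\bb EF(W+g)\le\big(\bb EF(W)\big)^{1/q}\exp\Big(\frac{\|g\|_2^2}{2(q-1)}\Big).
\end{equation}
By (A2), each $\phi\in C_c^\infty(\bb R^d)$ can be written as
\begin{equation}\label{e:g}
\phi=k*g_\phi,\qquad\|g_\phi\|_2\le C\|\phi\|_{H^m}.
\end{equation}
Hence $V$ and $V+\phi$ have equivalent laws, and the law of $V$ has full support in $C^2(B_r)$ for all $r$.

For $h\in\bb R$ define
\begin{equation*}
V^h(x):=\int_{\{y\cdot u\le h\}}k(x-y)\,W(dy),\qquad N(x):=\sup_{h\in\bb R}\max_{|\beta|\le3}|\partial^\beta V^h(x)|.
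\end{equation*}
By Kolmogorov's criterion these derivatives are jointly continuous in $(h,x)$. Moreover $V^h(x)=0$ for $h\le x\cdot u-1$, and $V^h(x)=V(x)$ for $h\ge x\cdot u+1$. The field $N$ is stationary, $N(x)$ depends on the noise in $B_1(x)$ only, and Fernique's theorem yields
\begin{equation}\label{e:tail}
\bb P\Big(\sup_{B_r}N>b\Big)\le Cr^de^{-cb^2},\qquad r\ge1,\ b>0.
\end{equation}

Tile $\bb R^d$ by the cubes $r(z+Q)$, $z\in\bb Z^d$, with $r\ge1$. Two cubes are adjacent if their closures meet. Suppose that each cube is declared \emph{bad} with probability at most $\rho\le1$, according to the noise within distance $3r$ from it. Then
\begin{equation}\label{e:animal}
\mb P\big(\text{some connected set of $n$ cubes containing $rQ$ has $\ge j$ bad cubes}\big)\le C^n\rho^{cj}.
\end{equation}
Indeed there are at most $C^n$ choices for the set and its bad subset, and among any $j$ cubes one finds $cj$ that are bad independently.

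Let $R_t$ be the number of unit cubes visited by the particle during $[0,t]$. Note that $\sup_{s\le t}|X_s|\le\sqrt d\,R_t$.

\begin{lemma}\label{l:range}
For $K$ large enough and $t\ge1$, $\mb P(R_t>Kt)\le Ce^{-cK^5t}$.
\end{lemma}
\begin{proof}
Call a unit cube bad if $|V|>b$ somewhere in its $1$-neighbourhood. Suppose that $R_t=n>Kt$ and that at least half of the visited cubes are not bad. Among them, at least $cn\ge2$ have disjoint $1$-neighbourhoods. In each of these neighbourhoods the particle covers a distance at least $1$, at speed at most $(2|E|+2b)^{1/2}$. Therefore $t\ge cn(2|E|+2b)^{-1/2}$. This is false for $b=c'K^2$, with $c'$ small and $K$ large. With this $b$, the event $\{R_t=n\}$ thus forces $n/2$ bad cubes. Apply \eqref{e:animal} with $\rho=Ce^{-cK^4}$ and sum over $n>Kt$.
\end{proof}

A point $x$ is \emph{$M$-tame} if $N\le M$ on $B_M(x)$. Define the set of irregular heights
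\begin{equation*}
\mc L_t(M):=\{X_s\cdot u:\ s\in[0,t],\ X_s\text{ is not $M$-tame or }|P_s\cdot u|<1/M\}.
\end{equation*}

\begin{lemma}\label{l:tame}
Let $A,\delta>0$. For all $M$ large enough,
\begin{equation*}
\varlimsup_t\frac1t\log\mb P\big(|\mc L_t(M)|>\delta t\big)\le-A.
\end{equation*}
\end{lemma}
\begin{proof}
The times with $|P_s\cdot u|<1/M$ contribute a set of heights of measure at most $t/M\le\delta t/2$. By Lemma~\ref{l:range} we may assume $R_t\le Kt$, with $K$ depending on $A$ only.

Consider cubes of side $M$. Unless the path has diameter $O(M)$, it meets at least $cM$ unit cubes in the $M$-neighbourhood of each such cube that it visits. For large $t$, the visited cubes of side $M$ therefore lie in a connected set of $\lceil CKt/M\rceil$ cubes. Call a cube bad if it contains a point that is not $M$-tame. By \eqref{e:tail} this has probability at most $e^{-cM^2}$ for large $M$. If $|\mc L_t(M)|>\delta t$, at least $\delta t/(2M\sqrt d)$ visited cubes are bad. By \eqref{e:animal} the probability is at most $\exp(CKt/M-c\,\delta Mt)$.
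\end{proof}

The next three lemmas are deterministic.

\begin{lemma}\label{l:sub}
Let $(x_r,p_r)_{0\le r\le s}$ be a trajectory for a potential $U\in C^2$, ending on $\Sigma_h$. Let $O$ be an open set containing neither $x_0$ nor any point of height $h$. Suppose that the trajectory visits some point of $O$ exactly once, with nonzero velocity. For small $\phi\in C^2_c(O)$, let $F(\phi)\in\Sigma_h$ be the state at which the trajectory for $U+\phi$ started at $(x_0,p_0)$ meets $\Sigma_h$, at a time close to $s$. Then $DF(0)$ maps $C_c^\infty(O)$ onto $\bb R^{2d-2}$.
\end{lemma}
\begin{proof}
The first variation $\xi$ of the position solves
\begin{equation*}
\ddot\xi=-\nabla^2U(x_r)\,\xi-\nabla\phi(x_r),\qquad\xi_0=\dot\xi_0=0,
\end{equation*}
and $DF(0)\phi$ differs from $(\xi_s,\dot\xi_s)$ by a multiple of the Hamiltonian vector field. The tangent space to $\Sigma_h$ is symplectic. The Hamiltonian vector field is symplectically orthogonal to it, and does not belong to it.

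If $DF(0)$ is not onto, some nonzero vector $Y$ tangent to $\Sigma_h$ is symplectically orthogonal to all the $(\xi_s,\dot\xi_s)$. Let $\eta$ solve $\ddot\eta=-\nabla^2U(x_r)\eta$ with $(\eta_s,\dot\eta_s)=Y$. Differentiating $\xi\cdot\dot\eta-\dot\xi\cdot\eta$, we get
\begin{equation*}
\int_0^s\eta_r\cdot\nabla\phi(x_r)\,dr=0
\end{equation*}
for all $\phi\in C_c^\infty(O)$, and by density for all $\phi\in C^1_c(O)$. Near the point that is visited once, the path is a single embedded arc. Taking $\phi$ that vanish on this arc, with arbitrary normal derivative, shows that $\eta_r=\alpha_rp_r$ on a subarc. Then $\int\alpha_r\frac d{dr}\phi(x_r)\,dr=0$ for $\phi$ supported near that subarc, so $\alpha$ is constant. Since $p_r$ solves the same linear equation as $\eta_r$, we have $\eta=\alpha p$ on $[0,s]$. So $Y$ is a multiple of the Hamiltonian vector field, a contradiction.
\end{proof}

\begin{remark}\label{r:sub}
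Let $\mc H\subset C_c^\infty(O)$ be a finite dimensional space on which $DF(0)$ is onto. By the inverse function theorem, the image under $F$ of Lebesgue measure on a small ball of $\mc H$ has a bounded density, which is bounded away from zero near $F(0)$. The restriction of $F$ to this ball depends continuously, in the $C^1$ sense, on $U\in C^2$ and on the initial state. So these bounds are uniform for nearby data.
\end{remark}

\begin{lemma}\label{l:connect}
Let $O=\{h<x\cdot u<h',\,|x^\perp|<R\}$, and let $U$ be $C^2$ near $\bar O$. Let $\zeta,\zeta'$ be states located at distinct points of the open bases of $O$, with $\zeta$ pointing strictly into $O$ and $\zeta'$ strictly out of it. Then there is $\phi\in C_c^\infty(O)$ such that the trajectory for $U+\phi$ goes from $\zeta$ to $\zeta'$ along a simple arc in $O$, with nonzero velocity.
\end{lemma}
\begin{proof}
Follow $\zeta$ forward and $\zeta'$ backward for a short time. This gives two disjoint arcs, strictly monotone in height, which enter a slightly smaller cylinder $O'$ with $\bar O'\subset O$. By mollification and a cutoff, choose $\phi_0\in C^2_c(O)$ such that $U_1=U+\phi_0$ is $C^\infty$ in $O'$, and so small in $C^2$ that the two arcs for $U_1$ keep these properties.

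Since $d\ge2$, the two arcs can be joined smoothly inside $O'$ into a simple curve $\gamma$, parametrised by arc length $\sigma$. Let $J$ be the compact parameter interval of the joining piece. Choose a function $w(\sigma)<E$ that is smooth near $J$ and equals $U_1\circ\gamma$ outside $J$. For small $\nu$ orthogonal to $\gamma'(\sigma)$ set
\begin{equation*}
\phi_1(\gamma(\sigma)+\nu)=\chi(|\nu|)\Big[w-U_1(\gamma)-\nu\cdot\big(2(E-w)\gamma''+\nabla U_1(\gamma)\big)\Big](\sigma),
\end{equation*}
where the cutoff $\chi$ equals $1$ near $0$ and has small support.

A curve in $\{U<E\}$ is traced by a trajectory for $U$ if and only if the normal part of $\nabla U$ along it is $-2(E-U)\gamma''$. Hence the bracket vanishes for $\sigma\notin J$, so that $\phi_1\in C_c^\infty(O')$, and $\gamma$ is traced by a trajectory for $U_1+\phi_1$. Finally, approximate $\phi_0+\phi_1$ in $C^2$ by elements of $C_c^\infty(O)$, and correct the final state by Lemma~\ref{l:sub} and Remark~\ref{r:sub}.
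\end{proof}

\begin{lemma}\label{l:junction}
Let $O=\{0<x\cdot u<2,\,|x^\perp|<2\}$ and $M\ge1$. There are $c_M,T_M>0$ and a probability $\pi$, carried by a bounded set in a finite dimensional subspace of $C_c^\infty(O)$, with the following property. If $\|U\|_{C^3(B_3)}\le2M$, $\zeta\in\Sigma(0,M)$, and $G\subset\Sigma(2u,M)$ is Borel, then
\begin{equation*}
\pi\big\{\phi:\text{the trajectory of $\zeta$ for $U+\phi$ leaves $O$ by time $T_M$, through $G$}\big\}\ge c_M|G|.
\end{equation*}
\end{lemma}
\begin{proof}
The triples $(U,\zeta,\zeta')$, with $U,\zeta$ as above and $\zeta'\in\Sigma(2u,M)$, have compact closure in $C^2(B_3)\times\bb R^{4d}$. Take a triple in this closure. Lemmas~\ref{l:connect} and~\ref{l:sub} give a function $\phi$ that sends $\zeta$ to $\zeta'$, and a finite dimensional space $\mc H\ni\phi$ on which the exit state is a submersion at $\phi$. The same $\mc H$ serves for nearby triples, and so does any larger space. By compactness one space $\mc H$ serves for all triples.

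For this $\mc H$, Remark~\ref{r:sub} bounds from below the density of the exit state near $\zeta'$, uniformly in a neighbourhood of each triple, with a bounded exit time. Extract a finite subcover, and let $\pi$ be uniform on a large ball of $\mc H$.
\end{proof}

\section{The functional $I$}
Here we compare $I$ with the cost of crossing a slab, and prove Proposition~\ref{p:I}. Observe first that $I$ is lower semicontinuous, because $\mc T_t(v',r)\subset\mc T_t(v,2r)$ when $|v-v'|<r$.

Let $y\in\bb R^d$ with $L:=y\cdot u\ge10$, and let $T,M>0$. We define the set of \emph{bridges} $G(y,T,M)$. It is empty unless
\begin{equation}\label{e:ends}
\|V^{L+1}-V^{-1}\|_{C^3(B_5\cup B_5(y))}\le M.
\end{equation}
If \eqref{e:ends} holds, it consists of the $\zeta\in\Sigma(0,M)$ whose trajectory leaves the slab $\{0<x\cdot u<L\}$ by time $T$, through $\Sigma(y,M)$, and stays in $B_{MT}$ until then. In the slab $V=V^{L+1}-V^{-1}$, so $G(y,T,M)$ depends only on the noise at heights in $]-1,L+1]$. It increases with $M$.

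\begin{definition}
A pair $(v,\alpha)$ with $v\cdot u>0$ and $\alpha>0$ is \emph{admissible} if there are $M$, $T_j\to+\infty$ and $y_j$ such that $y_j/T_j\to v$ and $\bb E|G(y_j,T_j,M)|\ge e^{-\alpha T_j}$.
\end{definition}

A bridge may take much less time than $T$, so we need a cheap way of stopping the particle. Let $G^*(t,M)$ be empty unless $\|V-V^{-1}\|_{C^3(B_5)}\le M$. Otherwise let it consist of the $\zeta\in\Sigma(0,M)$ whose trajectory stays in $B_3\cap\{x\cdot u>0\}$ during $]0,t]$. This set depends only on the noise at heights above $-1$.

\begin{lemma}\label{l:trap}
For each $\eta>0$ there are $M$ and $c_\eta>0$ such that $\bb E|G^*(t,M)|\ge c_\eta e^{-\eta t}$ for all $t>0$.
\end{lemma}
\begin{proof}
Use coordinates with $x_1=x\cdot u$. For $\lambda=\eta/(4d)$ let
\begin{equation*}
U_*(x)=E-\frac18+\frac{x_2^2}2-\frac{\lambda^2}2\Big((x_1-1)^2+\sum_{j\ge3}x_j^2\Big).
\end{equation*}
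The trajectory $r\mapsto(1-e^{-\lambda r},\frac12\sin r,0,\dots,0)$ starts on $\Sigma_0$ and converges to a periodic orbit. The return map of this orbit to $\{x_2=0,\,p_2>0\}$ is affine and diagonalisable, with eigenvalues $e^{\pm2\pi\lambda}$ and return time $2\pi$.

Let $V$ be close to $U_*$ in $C^2(B_3)$. The hyperbolic periodic orbit and its local stable manifold persist. Near the orbit the return time exceeds $6$, and the return map has Lipschitz constant at most $e^{7\lambda}$ in a suitable norm. Some trajectory of the stable manifold starts on $\Sigma_0$, close to the one above. All states of $\Sigma_0$ within distance $c_Ve^{-2\lambda t}$ from its initial state then stay in $B_3\cap\{x_1>0\}$ during $]0,t]$.

Thus for such $V$ we have $\inf_te^{\eta t}|G^*(t,M)|>0$ when $M$ is large enough. These $V$ have positive probability, so the same holds with positive probability for some fixed $M$.
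\end{proof}

\begin{proposition}\label{p:glue}
Let $(v_1,\alpha_1)$ and $(v_2,\alpha_2)$ be admissible, and let $\theta_1,\theta_2\ge0$ with $0<\theta_1+\theta_2\le1$. Then
\begin{equation*}
I(\theta_1v_1+\theta_2v_2)\le\theta_1\alpha_1+\theta_2\alpha_2.
\end{equation*}
\end{proposition}
\begin{proof}
Fix $\eta>0$ and $q>1$, and put $\alpha=\theta_1\alpha_1+\theta_2\alpha_2+\eta$. Take $M$ large enough for both pairs and for Lemma~\ref{l:trap}, and let $\pi$, $T_M$ be given by Lemma~\ref{l:junction}. For $i=1,2$ fix a term $(y^i,T^i)$ of the sequence associated with $(v_i,\alpha_i)$. Set
\begin{equation*}
n_i=\Big\lfloor\frac{\theta_it}{T^i+T_M}\Big\rfloor,\qquad n=n_1+n_2,\qquad w=\sum_{i=1}^2\theta_i\,\frac{y^i+2u}{T^i+T_M}.
\end{equation*}
Choose types $i(1),\dots,i(n)\in\{1,2\}$ so that, for each $l$, type $1$ occurs $\lfloor ln_1/n\rfloor$ times among the first $l$. Let $o_0=0$ and $o_l=o_{l-1}+y^{i(l)}+2u$.

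For $l\le n$, let $G_l$ be the set $G(y^{i(l)},T^{i(l)},M)$ constructed with $o_{l-1}$ as origin. Let $G_{n+1}$ be the set $G^*(t+1,M)$ constructed with $o_n$ as origin. These sets depend on the noise in disjoint regions, so they are independent. On the ball $B_3(o_l-2u)$, the potential is the sum of the contributions of the two regions that determine $G_l$ and $G_{l+1}$. If both sets are nonempty, its $C^3$ norm there is thus at most $2M$.

Let $\phi_1,\dots,\phi_n$ be independent with law $\pi$, and put
\begin{equation*}
\phi=\sum_{l=1}^n\phi_l(\,\cdot-o_l+2u).
\end{equation*}
The supports are disjoint and lie in the gaps between the slabs. So $\phi$ does not affect the motion inside the slabs, and $\|g_\phi\|_2^2\le C_Mn$ by \eqref{e:g}. Fix the noise and $\zeta\in G_1$, and apply Lemma~\ref{l:junction} to $\phi_1,\dots,\phi_n$ in turn. With probability at least $\prod_{l=2}^{n+1}c_M|G_l|$, the trajectory of $\zeta$ for $V+\phi$ runs through $G_2,\dots,G_{n+1}$, and reaches $G_{n+1}$ by time $\sum_in_i(T^i+T_M)\le t$.

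Such a trajectory has the following properties, with $s_0\in\,]0,1]$ and $D$ independent of $t$.
\begin{enumerate}[(i)]
\item It is in $B_2\cap\{x\cdot u>0\}$ during $]0,s_0]$.
\item It is within distance $D$ from $[0,tw]$ during $[0,t+1]$.
\item It is within distance $D$ from $tw$ during $[t,t+1]$.
\end{enumerate}
Let $F(U)\le C_M$ be the measure of the set of $\zeta\in\Sigma(0,M)$ whose trajectory for $U$ satisfies (i)--(iii). We have shown that
\begin{equation*}
\int\bb EF(V+\phi)\,d\pi^{\otimes n}\ge c_M^n\prod_{l=1}^{n+1}\bb E|G_l|\ge c_\eta\,c_M^n\,e^{-\alpha t}.
\end{equation*}
By \eqref{e:CM}, $\bb EF(V)\ge\exp\big(-q\alpha t-C_{M,q,\eta}(n+1)\big)$.

By (i) and \eqref{e:flux}, the states visited during $]0,s_0]$ by the trajectories counted in $F(V)$ have $\mu_V$-measure $s_0F(V)$. They are located in $B_2$, which is covered by finitely many integer translates of $Q$. Translation invariance, (ii) and (iii) then give $\mb P(\mc T_t(w,r))\ge c\,s_0\,\bb EF(V)$ for each $r>0$ and large $t$. Therefore
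\begin{equation*}
I(w)\le q\alpha+\frac{C_{M,q,\eta}}{\min(T^1,T^2)}.
\end{equation*}
Let $T^1,T^2\to+\infty$ along the two sequences, so that $w\to\theta_1v_1+\theta_2v_2$, and use lower semicontinuity. Then let $q\downarrow1$ and $\eta\downarrow0$.
\end{proof}

\begin{proposition}\label{p:extract}
Let $a,\alpha>0$ and $0<\eps<a/4$. Let $\mc E_t\subset\{X_t\cdot u\ge at\}$ be events with $\varlimsup_t\frac1t\log\mb P(\mc E_t)>-\alpha$. Then there is an admissible pair $(w,\alpha)$ with $a-2\eps\le w\cdot u\le a$. If $\mc E_t=\mc T_t(v,r)$, then moreover $\dist(w,\bb Rv)\le2r$.
\end{proposition}
\begin{proof}
By Lemmas~\ref{l:range} and~\ref{l:tame} there are $K$, $M\ge6$ and $\alpha'<\alpha$ such that
\begin{equation*}
\mc E'_t:=\mc E_t\cap\Big\{\sup_{s\le t}|X_s|\le Kt\Big\}\cap\{|\mc L_t(M)|\le\eps t/4\}
\end{equation*}
has probability at least $e^{-\alpha't}$ along a sequence $t\to+\infty$. By Fubini's theorem there are deterministic heights $h_1\in[\eps t/2,\eps t]$ and $h_2\in[(a-\eps)t,at]$ with
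\begin{equation*}
\mb P\big(\mc E'_t\cap\{h_1,h_2\notin\mc L_t(M)\}\big)\ge\tfrac14e^{-\alpha't}.
\end{equation*}
On this event, let $\sigma_2$ be the first time at height $h_2$, and $\sigma_1$ the last time before $\sigma_2$ at height $h_1$. Cover the parts of the two hyperplanes inside $B_{Kt}$ by unit discs. We find deterministic points $y_1,y_2$, at heights $h_1,h_2$, such that the event keeps probability at least $c_Kt^{-2d}e^{-\alpha't}$ when we also require $|X_{\sigma_i}-y_i|\le1$ for $i=1,2$.

The points $X_{\sigma_i}$ are $M$-tame and $P_{\sigma_i}\cdot u\ge1/M$. So the state at time $\sigma_1$ belongs to $G(y_2-y_1,t,M')$, constructed with $y_1$ as origin, for some $M'$ independent of $t$. Applying \eqref{e:flux} with $J=[-t,0]$,
\begin{equation*}
c_Kt^{-2d}e^{-\alpha't}\le Z^{-1}t\;\bb E|G(y_2-y_1,t,M')|.
\end{equation*}
Any limit point $w$ of the bounded sequence $(y_2-y_1)/t$ has the required properties.
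\end{proof}

\begin{lemma}\label{l:channel}
For all $\lambda$ large enough, $(\lambda u,C\lambda^5)$ is admissible.
\end{lemma}
\begin{proof}
Let $L$ be a large integer, and let $\mc N_r$ be the $r$-neighbourhood of $[0,Lu]$. The events $\{\sup_{B_6(ju)}N>M_0\}$, $0\le j\le L$, have bounded range of dependence, and small probability if the constant $M_0$ is large. By the Lov\'asz local lemma \cite[Chapter~5]{AS}, the event $\Omega_L=\{N\le M_0\text{ on }\mc N_5\}$ has probability at least $2^{-L-1}$.

Put $\kappa=2dM_0$. Since $\int k\ne0$, convolution with $k$ is a bijection on polynomials in $x^\perp$ of degree at most two. Restricting a suitable polynomial to $\mc N_6$, we get $g$ with
\begin{equation*}
\|g\|_\infty\le C\lambda^2,\qquad\|g\|_2^2\le C\lambda^4L,\qquad k*g=-\lambda^2-\kappa|x^\perp|^2\quad\text{on }\mc N_5.
\end{equation*}

On $\Omega_L$, consider the trajectories for $V+k*g$ that start on $\Sigma_0$ with $p^\perp=0$ and $|x^\perp|\le1/2$. As long as they stay in the cylinder $\{|x^\perp|\le1/2,\ 0\le x\cdot u\le L\}$, both $x^\perp$ and $\ddot x^\perp$ are bounded by $C$, and hence so is $p^\perp$. Conservation of energy then gives $p\cdot u\ge5\lambda/4$. On the lateral boundary
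\begin{equation*}
\frac{d^2}{dt^2}\frac{|x^\perp|^2}2=|p^\perp|^2+\frac\kappa2-x^\perp\cdot\nabla V>0.
\end{equation*}
So a trajectory that touches this boundary leaves the cylinder at once. If all of them did so before reaching height $L$, the value of $x^\perp$ at the exit would define a continuous retraction of the disc $\{|x^\perp|\le1/2\}$ onto its boundary. This is impossible (Wa\.zewski's argument), so one of them crosses the cylinder.

The Hessian of $V+k*g$ is bounded by $C$ on $\mc N_5$. By Gronwall's lemma, the states of $\Sigma_0$ within distance $c_\lambda e^{-CL}$ from this one cross the slab with $|x^\perp|\le1$ and $p\cdot u\ge\lambda$. Also \eqref{e:ends} holds for the noise $W+g$, with $M=C\lambda^2$. Thus on $\Omega_L$ the noise $W+g$ satisfies $|G(Lu,L/\lambda,M)|\ge c_\lambda e^{-CL}$. By \eqref{e:CM} with $q=2$, for large $L$ and $T=L/\lambda$,
\begin{equation*}
\bb E|G(Lu,T,M)|\ge e^{-C\lambda^4L}=e^{-C\lambda^5T}.\qedhere
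\end{equation*}
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:I}]
Lemma~\ref{l:channel} and Proposition~\ref{p:glue} give
\begin{equation}\label{e:ray}
I(\lambda u)\le C(\lambda+\lambda^5),\qquad\lambda>0.
\end{equation}
By lower semicontinuity $I(0)=0$.

Let $v_1,v_2$ be such that $0\notin[v_1,v_2]$, and choose $u$ with $v_i\cdot u>0$ for $i=1,2$. Let $\alpha_i>I(v_i)$. For small $r$, apply Proposition~\ref{p:extract} to $\mc T_t(v_i,r)$, with $a=v_i\cdot u-r$ and $\eps=r$. This gives admissible pairs $(w_i,\alpha_i)$ such that $w_i\to v_i$ as $r\downarrow0$. By Proposition~\ref{p:glue} and lower semicontinuity,
\begin{equation*}
I(\theta_1v_1+\theta_2v_2)\le\theta_1I(v_1)+\theta_2I(v_2),\qquad\theta_i\ge0,\quad\theta_1+\theta_2\le1.
\end{equation*}
In particular $I(\theta v)\le\theta I(v)$ for $\theta\in[0,1]$.

If instead $0\in[v_1,v_2]$, a convex combination $\theta_1v_1+\theta_2v_2$ equals $\theta v_i$ for some $i$ and $\theta\in[0,\theta_i]$, so the convexity inequality holds again. Hence $I$ is convex.

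The upper bound follows from convexity and from \eqref{e:ray} in the $2d$ coordinate directions. The lower bound follows from Lemma~\ref{l:range}.
\end{proof}

\section{Large deviations of the position}
\begin{proof}[Proof of Theorem~\ref{t:ld}, upper bound]
Let $0<\alpha<I(v)$. The closed convex set $\{I\le\alpha\}$ contains $0$ and does not contain $v$. So there are a unit vector $u$, $a\in\,]0,v\cdot u[$ and $\eps\in\,]0,a/4[$ such that $w\cdot u<a-2\eps$ whenever $I(w)\le\alpha$. By Proposition~\ref{p:glue}, no pair $(w,\alpha)$ with $w\cdot u\ge a-2\eps$ is admissible. Proposition~\ref{p:extract} then yields
\begin{equation*}
\varlimsup_t\frac1t\log\mb P(X_t\cdot u\ge at)\le-\alpha.
\end{equation*}
The half-space $\{w\cdot u\ge a\}$ is a neighbourhood of $v$, so a finite covering gives the bound for compact sets. Lemma~\ref{l:range} provides exponential tightness, which extends it to closed sets \cite[Lemma~1.2.18]{DZ}.
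\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:ld}, lower bound]
If $\mc O$ is open and $v\in\mc O$, then $\mc T_t(v,r)\subset\{X_t/t\in\mc O\}$ for small $r$. The bound follows from \eqref{e:I}.
\end{proof}

It remains to prove Theorem~\ref{t:pos}. We first show that few states cross a thick slab. We then show that, whatever its past, the particle is unlikely to find one of these states quickly.

Let $S_{h,\ell}\subset\Sigma_h$ be the set of states whose trajectory reaches height $h+\ell$ before coming back to height $h$. It depends only on the restriction of $V$ to $\{x\cdot u\ge h\}$.

\begin{lemma}\label{l:flux}
$\Theta(\ell):=\bb E\big|S_{0,\ell}\cap\{|x|\le1\}\big|$ tends to $0$ as $\ell\to+\infty$.
\end{lemma}
\begin{proof}
The sets $S_{0,\ell}$ decrease to a set $S$, whose trajectories stay at positive height forever. By dominated convergence it suffices to show that $|S|=0$ a.s. Suppose the contrary, and fix $V$ with $|S|>0$.

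Write $\bar\zeta$ for the state $\zeta$ with reversed momentum. Choose two Lebesgue density points $\zeta_1,\zeta_2$ of $S$ with distinct positions. By Lemma~\ref{l:connect} there is $\phi\in C_c^\infty(\{x\cdot u<0\})$ such that the trajectory for $V+\phi$ goes from $\bar\zeta_1$ to $\zeta_2$ at negative heights. For $\zeta$ in a small ball $B\subset\Sigma_0$ around $\zeta_1$, let $\Psi_\phi(\zeta)\in\Sigma_0$ be the state at which the trajectory of $\bar\zeta$ returns to height $0$. This map is a volume preserving diffeomorphism onto its image, and sends $\zeta_1$ to $\zeta_2$. Therefore
\begin{equation*}
\int_B\mb 1_S(\zeta)\,\mb 1_S(\Psi_\phi(\zeta))\,d\zeta>0.
\end{equation*}
The set $S$ is not affected by $\phi$. The integral is continuous in $\phi\in C^2$, as one sees by approximating the second indicator in $L^1$ by continuous functions. So $\phi$ may be taken in a fixed countable subset of $C_c^\infty(\{x\cdot u<0\})$, dense for the $C^2$ norm.

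If $\zeta\in S$ and $\Psi_\phi(\zeta)\in S$, time reversal shows that the full trajectory through $\bar\zeta$ has negative height during a nonempty bounded set of times. By \eqref{e:flux}, there is thus a deterministic $\phi$ such that, with positive probability, such trajectories fill a set of positive $\mu_{V+\phi}$-measure. As the laws of $V+\phi$ and $V$ are equivalent, the same holds for $V$.

Along such a trajectory, $s\mapsto X_s\cdot u$ attains its infimum over $\bb R$, and does so for a last time $\vartheta$. By translation invariance, $\vartheta$ exists with positive $\mb P$-probability. But the increments are stationary, so $\mb P(\vartheta\in[j,j+1[)$ does not depend on $j\in\bb Z$, and must vanish. This is a contradiction.
\end{proof}

Let $M\ge10$, and let $(x_r,p_r)_{r\ge0}$ be a trajectory for a potential $U$, with $x_0=0$. We say that it has an \emph{$M$-departure} at time $s$, through the state $(x_s,p_s)$, if $\|U\|_{C^3(B_M)}\le M$ and there is $s'\in[s,M]$ such that
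\begin{equation}\label{e:dep}
\begin{gathered}
x_s\cdot u=2,\qquad p_s\cdot u\ge1/M,\qquad x_r\in B_{M-1}\ \text{ for }r\in[0,s'],\\
x_r\cdot u\ge2\ \text{ for }r\in[s,s'],\qquad x_{s'}\cdot u\ge1+\max_{0\le r\le s}x_r\cdot u.
\end{gathered}
\end{equation}
The trajectory may cross the strip $O=\{0<x\cdot u<2\}$ many times before $s$. The next lemma shows that a perturbation in the strip randomises the state of departure nonetheless.

\begin{lemma}\label{l:spread}
For each $M\ge10$ there is a probability $\pi'$, carried by a bounded set in a finite dimensional subspace of $C_c^\infty(O)$, with the following property. For all $U\in C^3$, all states $\zeta$ located at $0$, and all Borel $S\subset\Sigma_2$,
\begin{equation*}
\pi'\big\{\phi:\text{the trajectory of $\zeta$ for $U+\phi$ has an $M$-departure through $S$}\big\}\le C_M|S|.
\end{equation*}
\end{lemma}
\begin{proof}
Let $\mc K$ be the closure in $C^2(B_M)\times\bb R^{2d}\times[0,M]$ of the set of $(U,\zeta,s)$ such that $s$ is an $M$-departure time. It is compact, and its elements satisfy \eqref{e:dep} for some $s'$.

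We claim that Lemma~\ref{l:sub} applies to each element of $\mc K$. More precisely, for all $r<s$ close to $s$, the point $x_r\in O$ is visited only once during $[0,s]$. Otherwise there are $r_j\uparrow s$ and $r'_j\ne r_j$ in $[0,s]$ with $x_{r_j}=x_{r'_j}$, and we may assume $r'_j\to\bar r$. Since $p_s\ne0$, we have $\bar r<s$. Then $x_{\bar r}=x_s$, and $|p_{\bar r}|=|p_s|$ by conservation of energy. The identity $x_{r_j}-x_s=x_{r'_j}-x_{\bar r}$ shows that the two momenta are parallel. So $p_{\bar r}=\pm p_s$.

If $p_{\bar r}=p_s$, the trajectory has period $s-\bar r$, which contradicts the last condition in \eqref{e:dep}. If $p_{\bar r}=-p_s$, then $x_{s+r}=x_{\bar r-r}$ for $0\le r\le\min(\bar r,s'-s)$. As $x_0$ has height $0$, the fourth condition in \eqref{e:dep} forces $s'-s<\bar r$. Then $x_{s'}$ was visited before time $s$, which again contradicts the last condition. The claim is proved.

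By Lemma~\ref{l:sub} and compactness, there is one finite dimensional space $\mc H\subset C_c^\infty(O)$ on which the differential is onto for all elements of $\mc K$. By Remark~\ref{r:sub} and compactness again, there are $\varrho,C_M>0$ with the following property. For $(U,\zeta,s)\in\mc K$, consider the $\phi\in\mc H$ with $|\phi|<\varrho$ such that the trajectory for $U+\phi$ meets $S$ during $]s-\varrho,s+\varrho[$. They form a set of measure at most $C_M|S|$.

Let $\pi'$ be uniform on the unit ball of $\mc H$. Given $U$ and $\zeta$, consider the set of pairs $(\phi,s)$ with $|\phi|\le1$ and $(U+\phi,\zeta,s)\in\mc K$. It can be covered by products of balls of radius $\varrho$ centred at its own points, and their number is bounded in terms of $M$ only. Apply the previous bound at each centre.
\end{proof}

For $h\ge d$, let $\tau_h$ be the first positive time at height $h$. Let $\mc F_h$ be generated by the initial state and by the restriction of $V$ to $\{x\cdot u\le h\}$. Both $\tau_h$ and the state at time $\tau_h$ are $\mc F_h$-measurable.

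For $\ell\ge M$, let $A_h(M,\ell)$ be the event that $\tau_h<+\infty$ and that the trajectory after $\tau_h$, seen with $X_{\tau_h}$ as origin, has an $M$-departure through a state of $S_{h+2,\ell}$. This event belongs to $\mc F_{h+2+\ell}$.

\begin{lemma}\label{l:cond}
$\mb P(A_h(M,\ell)\,|\,\mc F_h)\le C_M\,\Theta(\ell)^{1/2}$.
\end{lemma}
\begin{proof}
Write $k_x=k(x-\cdot)$. Let $\Pi$ be the projection of $L^2$ onto the orthogonal complement of $\{k_x:x\cdot u\le h\}$, and set $V'(x)=W(\Pi k_x)$. Then $V'$ has a $C^3$ version, and $V-V'$ is $\mc F_h$-measurable. The field $V'$ has the same law under $\mb P$ as under $\bb P$, and is independent of $\mc F_h$, because $Q$ lies below height $h$. Moreover $V=V'$ on $\{x\cdot u\ge h+2\}$.

If $\phi\in C_c^\infty(\{x\cdot u>h\})$, then $\langle g_\phi,k_x\rangle=\phi(x)$ shows that $\Pi g_\phi=g_\phi$. Adding $g_\phi$ to the noise thus adds $\phi$ to $V'$ and leaves $V-V'$ unchanged.

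Now freeze $V-V'$ and the initial state, with $\tau_h<+\infty$, and write the indicator of $A_h(M,\ell)$ as $f(V')$. Translate the measure $\pi'$ of Lemma~\ref{l:spread} to $X_{\tau_h}$. Let $S$ be the part of $S_{h+2,\ell}$ located in $B_M(X_{\tau_h})$. It is not affected by the functions in the support of $\pi'$, and by stationarity $\bb E|S|\le C_M\Theta(\ell)$. Hence
\begin{equation*}
\int\bb Ef(V'+\phi)\,\pi'(d\phi)\le C_M\Theta(\ell).
\end{equation*}
Choose $\phi$ in the support of $\pi'$ with $\bb Ef(V'+\phi)\le C_M\Theta(\ell)$. Since $\|g_\phi\|_2\le C_M$, the lemma follows from \eqref{e:CM} with $F=f(V'+\phi)$, $g=-g_\phi$ and $q=2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:pos}]
Letting $u$ run over the $2d$ coordinate directions, it suffices to show that $\mb P(\tau_L\le t)$ decays exponentially, where $L=at$ and $a>0$ is arbitrary.

\emph{Choice of scales.} Take $M_0$ as in Lemma~\ref{l:tame}, with $A=1$ and $\delta=a/20$. Put
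\begin{equation*}
v_0=(2|E|+2M_0)^{1/2},\qquad n=\lceil20v_0/a\rceil,\qquad K=20n/a,\qquad r_0=2.
\end{equation*}
For $i=1,\dots,n$ define $M_i$, $\ell_i$ and $r_i$ recursively. First take $M_i\ge10$ as in Lemma~\ref{l:tame}, with $A=1$ and $\delta=a/(20n)$, and so large that
\begin{equation}\label{e:Mi}
K(r_{i-1}+1)\,(2|E|+2M_i)^{1/2}\le M_i-1.
\end{equation}
Then, by Lemmas~\ref{l:flux} and~\ref{l:cond}, take $\ell_i\ge\max(M_i,r_{i-1})$ such that
\begin{equation*}
\mb P(A_h(M_i,\ell_i)\,|\,\mc F_h)\le\frac1{8n}\qquad\text{for all }h\ge d.
\end{equation*}
Finally set $r_i=\ell_i+2$. With $D=r_n$ and $A_h=\bigcup_iA_h(M_i,\ell_i)$, we have $A_h\in\mc F_{h+D}$ and $\mb P(A_h|\mc F_h)\le1/8$.

\emph{The events $A_h$ are rare.} Let $J=\lceil L/D\rceil$. By successive conditioning, for each $h\ge d$,
\begin{equation*}
\mb E\exp\Big(\sum_{j=0}^{J-1}\mb 1_{A_{h+jD}}\Big)\le\Big(1+\frac{e-1}8\Big)^J\le e^{J/4}.
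\end{equation*}
Averaging over $h\in[d,d+D[$ and using Jensen's inequality,
\begin{equation*}
\mb E\exp\Big(\frac1D\int_d^{d+JD}\mb 1_{A_h}\,dh\Big)\le e^{J/4}.
\end{equation*}
Markov's inequality gives
\begin{equation}\label{e:rare}
\mb P\Big(\int_d^L\mb 1_{A_h}\,dh\ge L/2\Big)\le2e^{-L/(4D)}.
\end{equation}

\emph{A fast particle realises $A_h$ for most $h$.} Outside an event of exponentially small probability, $|\mc L_t(M_0)|\le L/20$ and $|\mc L_t(M_i)|\le L/(20n)$ for $1\le i\le n$. Assume this, and assume $\tau_L\le t$. We discard the $h\in[d,L-D]$ of the following three kinds.
\begin{enumerate}[(1)]
\item Height $h+2$ is visited more than $n$ times during $[0,t]$. At heights outside $\mc L_t(M_0)$ the speed is at most $v_0$. By the area formula, the integral of the number of visits over these heights is at most $v_0t$. So we discard a measure at most $L/20+v_0t/n\le L/10$.
\item One of $h$, $h+2$ belongs to $\mc L_t(M_i)$ for some $i\ge1$. We discard a measure at most $L/10$.
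\item $\tau_{h+r}-\tau_h>Kr$ for one of the $n$ values $r=r_{i-1}+1$. Since $\int_d^{L-r}(\tau_{h+r}-\tau_h)\,dh\le rt$, we discard a measure at most $nt/K=L/20$.
\end{enumerate}
For large $t$ the remaining heights have measure at least $L/2$. Let $h$ be one of them. We show that $A_h$ occurs.

For $0\le i\le n$, let $\sigma_i$ be the last time at height $h+2$ in $[0,\tau_{h+r_i}]$. This nondecreasing sequence has $n+1$ terms and takes at most $n$ values. Hence $\sigma_{i-1}=\sigma_i$ for some $i\ge1$. Put
\begin{equation*}
s=\sigma_i-\tau_h,\qquad s'=\tau_{h+r_{i-1}+1}-\tau_h\le K(r_{i-1}+1)\le M_i.
\end{equation*}
The point $X_{\tau_h}$ is $M_i$-tame. This gives the required bound on the $C^3$ norm, and by \eqref{e:Mi} the particle stays in $B_{M_i-1}(X_{\tau_h})$ during $[\tau_h,\tau_h+s']$. Since $h+2\notin\mc L_t(M_i)$, we have $P_{\sigma_i}\cdot u\ge1/M_i$.

After time $\sigma_i$ the particle stays above height $h+2$ until it reaches $h+r_i$. So its state at time $\sigma_i$ is in $S_{h+2,\ell_i}$, and the fourth condition in \eqref{e:dep} holds because $r_i\ge r_{i-1}+1$. Finally $\sigma_i=\sigma_{i-1}\le\tau_{h+r_{i-1}}$, so the height does not exceed $h+r_{i-1}$ before time $\sigma_i$. This is the last condition in \eqref{e:dep}.

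Thus $A_h(M_i,\ell_i)$ occurs, and \eqref{e:rare} gives the exponential bound. By \eqref{e:I} it follows that $I(v)>0$ for $v\ne0$, while $I(0)=0$ by Proposition~\ref{p:I}.
\end{proof}

\end{document}
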